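\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,fullpage}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fz}{\mathfrak z}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Kah}{\text{\rm K\"ah}}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
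\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{Ramified tropical principal bundles and skeletons of moduli spaces in higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive group and $X$ a curve of genus at least two over a non-Archimedean field of residue characteristic zero. We show that the moduli space of semistable $G$-bundles on $X$ has a canonical skeleton of Kontsevich--Soibelman type, and that this skeleton is a moduli space of tropical $G$-bundles on the skeleton of $X$. The tropical bundles may ramify over the vertices, and their semistability is governed by the multiplicative Horn inequalities. This carries a theorem of Gross, Kuhrs, Ulirsch, and Zakharov from Tate curves to curves of every higher genus.
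\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $K$ be an algebraically closed, complete, nontrivially valued non-Archimedean field whose residue field $k$ has characteristic $0$. Let $X$ be a smooth projective curve of genus $g\geq1$ over $K$ with minimal skeleton $\Gamma$. Baker and Rabinoff \cite{BR} proved that the skeleton of the Jacobian of $X$ is the Jacobian of $\Gamma$. Now let $G$ be a connected reductive group, and let $\M$ be the moduli space of semistable $G$-bundles of degree $d\in\pi_1(G)$ on $X$ \cite{Ram}. When $X$ is a Tate curve, Gross, Kuhrs, Ulirsch, and Zakharov \cite{GKUZ} identified the essential skeleton of $\M$ with a moduli space of tropical $G$-bundles on $\Gamma$, following the case of $\GL_r$ in \cite{GUZ}.

They raise the problem of extending this to Mumford curves of higher genus, and expect that a finer notion of tropical bundle is needed. There is a second difficulty: for semisimple $G$ and $g\geq 2$ the variety $\M$ is unirational, so there are no pluricanonical forms with which to define a skeleton. In this article we resolve both difficulties, for all $G$, all degrees, and all reduction types of $X$.

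\subsection*{Ramified tropical bundles}

A tropical vector bundle in \cite{GUZ} is a line bundle on a free cover of $\Gamma$. We use instead the cover that is trivial over the edges and totally ramified over the vertices. For general $G$ this leads to a \emph{ramified tropical $G$-bundle}. It is given, up to equivalence, by a real cocharacter on each edge and an element of $\pi_1(G)$ at each vertex. The cocharacters define conjugacy classes in a compact group. The bundle is \emph{semistable} if the classes around each vertex occur as the boundary holonomies of a flat connection. We write $\N^{d,\sst}_G(\Gamma)$ for the space of semistable objects of degree $d$.

\begin{maintheorem}[Proposition \ref{prop:polytope}]
The space $\N^{d,\sst}_G(\Gamma)$ is a finite quotient of the product of a convex rational polytope and a real torus. It is a convex polytope if $G$ is semisimple and simply connected. If $g\geq2$ and the stable reduction of $X$ has $m$ nodes, its dimension is $m\cdot\operatorname{rk}[G,G]+b_1(\Gamma)\dim Z(G)$.
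\end{maintheorem}

\subsection*{Tropicalization in arbitrary genus}

A \emph{metric} on a $G$-bundle is an integral structure at the vertices of $\Gamma$ that is split by a maximal torus along each edge. It determines a ramified tropical bundle, together with a parabolic bundle on each component of the reduction of $X$. The metric is \emph{flat} if these parabolic bundles are semistable.

\begin{maintheorem}[Theorems \ref{thm:flat} and \ref{thm:trop}]
Every point of $\M^\an$ is represented by a bundle with a flat metric, and the associated tropical bundle depends only on the point. The resulting map $\Trop\colon\M^\an\to\N^{d,\sst}_G(\Gamma)$ is continuous and surjective.
\end{maintheorem}

\subsection*{The skeleton}

Let $g\geq 2$, and let $\M^\rs\subseteq\M$ be the smooth dense open set of stable bundles with automorphism group $Z(G)$. Its canonical bundle $\omega$ carries Temkin's K\"ahler seminorm $\|\cdot\|_\Kah$ \cite{Tem}, which depends only on the analytic space. It is also the determinant of cohomology of the adjoint bundle, so a flat metric gives it a norm $\|\cdot\|_\can$. We define the \emph{skeleton} $\Sigma(\M)$ as the locus where $\|\cdot\|_\Kah/\|\cdot\|_\can$ is maximal. This is the construction of Kontsevich and Soibelman \cite{KS,MN}, with a metric on $\omega$ in place of a volume form, as in \cite{BJ}. When $G$ is a torus, invariant volume forms have constant norm $\|\cdot\|_\can$, and $\Sigma(\M)$ is the essential skeleton. Our main result is the following.

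\begin{maintheorem}[Proposition \ref{prop:compare} and Theorems \ref{thm:main} and \ref{thm:coprime}]\label{thm:C}
Let $g\geq2$. The norm $\|\cdot\|_\can$ does not depend on the flat metric and is a continuous metric on $\omega$. The map $\Trop$ restricts to a homeomorphism from $\Sigma(\M)$ onto $\N^{d,\sst}_G(\Gamma)$, and there is a canonical continuous retraction $\rho$, with path-connected fibers, for which the diagram
\[
\begin{tikzcd}[row sep=small]
&\Sigma(\M)\arrow[dd,"\cong"]\\
\M^\an\arrow[ur,"\rho"]\arrow[dr,"\Trop"']&\\
&\N^{d,\sst}_G(\Gamma)
\end{tikzcd}
\]
commutes. For vector bundles of coprime rank and degree, $\rho$ is a strong deformation retraction.
\end{maintheorem}

As for abelian varieties, $\rho(x)$ is the limit of the generic points of growing balls around $x$. For $G=\SL_2$ and a Mumford curve with trivalent skeleton, $\Sigma(\M)$ has the full dimension $3g-3$ and is the polytope of Jeffrey and Weitsman \cite{JW}.

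\subsection*{Further discussion and remarks}

Weights in an alcove at the nodes of a degenerating curve are familiar from symplectic geometry \cite{JW,BHu} and from degenerations of moduli of bundles \cite{Bal}. The torsion-free sheaves of Section \ref{sec:metrized} are those studied by Faltings \cite{Fa3}. To our knowledge, these weights have not previously been shown to define a continuous map on $\M^\an$, or to parametrize an intrinsic subset of it.

The existence of flat metrics is a statement of Narasimhan--Seshadri type. Faltings \cite{Fa1} proved a result of this kind for vector bundles on Mumford curves, using representations of the Schottky group. Zhang \cite{Zha} has conjectured another, which we do not address, and harmonic norms on quiver representations are studied in \cite{HKKP,BB}. Our proof combines Langton's elementary modifications \cite{Lan}, an analogue of Donaldson's functional \cite{Don}, and Faltings' theta functions \cite{Fa2}. The homotopy in Section \ref{sec:skeleton} follows Berkovich \cite{Ber}.

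We do not prove that $\rho$ is a deformation retraction outside the coprime case. Residue characteristic $0$ is used both for tensor products of semistable bundles and for the K\"ahler seminorm.

\section{Ramified tropical principal bundles}

In this section, we define the tropical moduli space. We use the split form of $G$ over $\mathbb Q$, with maximal torus $T$, cocharacter lattice $\check M$, roots $R$, and Weyl group $W$. Thus $\pi_1(G)=\check M/\langle\check R\rangle$. Let $\fz_\R\subseteq\check M_\R$ be the annihilator of $R$, and let $\fz_\Z=\fz_\R\cap\check M$. We write $\lambda=\lambda^c+\lambda^s$ according to $\check M_\R=\fz_\R\oplus\langle\check R\rangle_\R$.

Let $G_c$ be the compact simply connected group with root system $R$, and put $\ex(\lambda)=\exp(2\pi i\lambda^s)\in G_c$. This identifies the closed alcove $\mathfrak A$ with the set of conjugacy classes of $G_c$. For $d\in\pi_1(G)$, both $d^c$ and the central element $\ex(d)$ are well defined.

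\subsection{Weight data and stability}

Let $\Gamma$ be a connected metric graph with a fixed loopless model and a genus $g_v$ at each vertex. An oriented edge $h\colon v\to v'$ has length $\ell_h$ and reverse $\bar h$. We say that $h$ is an edge \emph{at} $v$.

\begin{definition}\label{def:trop}
A \emph{weight datum} consists of elements $d_v\in\pi_1(G)$ and $a_h\in\check M_\R$ with $a_{\bar h}=-a_h$. Its \emph{degree} is $\sum_v d_v$. A \emph{ramified tropical $G$-bundle} is a weight datum up to the following moves:
\begin{itemize}
\item[(i)] for one edge $h\colon v\to v'$ and $\lambda\in\check M$, replace $(a_h,d_v,d_{v'})$ by $(a_h-\lambda,d_v+\lambda,d_{v'}-\lambda)$;
\item[(ii)] for one edge $h$ and $w\in W$, replace $a_h$ by $wa_h$;
\item[(iii)] given elements $c_v\in\fz_\R$, add $(c_v-c_{v'})/\ell_h$ to $a_h$ for all $h\colon v\to v'$.
\end{itemize}
It is \emph{semistable} if for every vertex $v$ the equation
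\begin{equation}\label{eq:horn}
\ex(d_v)\prod_{i=1}^{g_v}[A_i,B_i]\prod_{h\text{ at }v}S_h=1
\end{equation}
has a solution in $G_c$ with each $S_h$ conjugate to $\ex(a_h)$.
\end{definition}

The moves preserve the degree and semistability. We give the set $\N_G^d(\Gamma)$ of ramified tropical $G$-bundles of degree $d$ the quotient topology.

Every element of $G_c$ is a commutator, by Got\^o's theorem, so \eqref{eq:horn} imposes no condition when $g_v>0$. When $g_v=0$, it defines a convex rational polytope in a product of alcoves \cite[Corollary 4.13]{MW}. This polytope is cut out by the multiplicative Horn inequalities \cite[Theorem 1.1]{TW}, which for $\mathrm{SU}(r)$ are due to Agnihotri--Woodward and Belkale. The central factor $\ex(d_v)$ can be absorbed into one $S_h$ by an affine automorphism of $\mathfrak A$.

\subsection{The moduli space}

Fix an orientation of $\Gamma$ and a vertex $v_0$. A weight datum of degree $d$ is \emph{standard} if $d_v=0$ for $v\neq v_0$.

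\begin{proposition}\label{prop:polytope}
The space $\N_G^{d,\sst}(\Gamma)$ is the quotient of $\Delta\times H_1(\Gamma,\fz_\R/\fz_\Z)$ by a finite group, where $\Delta\subseteq\mathfrak A^{E(\Gamma)}$ is a convex rational polytope. The group is trivial if $\pi_1(G)=0$. If $\Gamma$ subdivides a stable graph with $m$ edges, then $\dim\Delta=m\dim\mathfrak A$.

Moreover, there is a compact box $\Omega\subseteq\check M_\R^{E(\Gamma)}$ with integral vertices such that every point of $\N^d_G(\Gamma)$ has a standard representative with $a\in\Omega$.
\end{proposition}

\begin{proof}
Move (i) makes a datum standard. Move (iii) then brings $a^c$ into $H_1(\Gamma,\fz_\R)$, with a unique result. The remaining identifications come from the preimage of $H_1(\Gamma,\pi_1(G))$ in $(\check M\rtimes W)^{E(\Gamma)}$. This group contains $(\langle\check R\rangle\rtimes W)^{E(\Gamma)}\times H_1(\Gamma,\fz_\Z)$ as a normal subgroup of finite index, and the quotient by the subgroup is $\mathfrak A^{E(\Gamma)}\times H_1(\Gamma,\fz_\R/\fz_\Z)$. This proves everything except the dimension formula.

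At a bivalent vertex of genus $0$, the class on one edge determines the class on the other, so it suffices to consider the stable vertices. The lifts of Coxeter elements lie in a single conjugacy class $\mathcal C$ of $G_c$, which is stable under inversion and under the center. Every element of the maximal torus is a product of two such lifts, so $\mathcal C\cdot\mathcal C=G_c$. Hence, at a vertex of valence at least $3$, equation \eqref{eq:horn} is solvable whenever all classes but one equal $\mathcal C$. By convexity it is solvable whenever all classes are near $\mathcal C$.
\end{proof}

\begin{example}\label{ex:trop}
\begin{itemize}
\item[]
\item[$\mathbb G_m$:] Arrange that $a_h\in[0,1]$ on each positively oriented edge $h\colon v\to v'$, and let $x_h\in h$ have distance $a_h\ell_h$ from $v'$. The divisor $\sum d_vv+\sum(x_h-v')$ identifies $\N^{d,\sst}_{\mathbb G_m}(\Gamma)$ with $\Pic^d(\Gamma)$.
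\item[$\GL_r$:] Replace each edge of $\Gamma$ by $r$ parallel copies to obtain a harmonic cover $\Gamma'\to\Gamma$. Then $\N_{\GL_r}^d(\Gamma)=\Pic^d(\Gamma')/\operatorname{Aut}(\Gamma'/\Gamma)$.
\item[$\SL_2$:] Here $\mathfrak A=[0,\frac12]$. At a trivalent vertex of genus $0$, the conditions are the three triangle inequalities and $a_1+a_2+a_3\leq1$.
\end{itemize}
\end{example}

\section{Metrized bundles}\label{sec:metrized}

In this section, we define metrics on bundles over $X$ and compare different flat metrics.

\subsection{Parabolic bundles}

Let $C$ be a smooth projective curve over an algebraically closed field of characteristic $0$, with marked points $p_h$. Take a vector bundle on $C$, a basis near each $p_h$, and real numbers $b_{h,i}$. For a rational section $s$ with coordinates $s_i$, put
\[
\ord_{p_h}(s)=\min_i\big(\ord_{p_h}(s_i)+b_{h,i}\big),
\]
and let $\ord_p$ be the usual order at the other points. The generic fiber together with the functions $\ord_p$ is a \emph{parabolic bundle}. Its \emph{weights} at $p_h$ are the $b_{h,i}$ modulo $\Z$. Morphisms are the linear maps that do not decrease any $\ord_p$. Subspaces, quotients, duals, and tensor products inherit parabolic structures. In rank one the degree is $\sum_p\ord_p(s)$, and in general it is the degree of the determinant.

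A \emph{parabolic $G$-bundle} is a $G$-bundle with a trivialization near each $p_h$ and elements $a_h\in\check M_\R$. Each representation of $G$ then gives a parabolic bundle, in which a basis vector of weight $\chi$ has $b=\chi(a_h)$. The parabolic $G$-bundle is \emph{semistable} if its adjoint bundle is. We use the following known facts.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item Tensor products and exterior powers of semistable parabolic bundles are semistable. A morphism between semistable parabolic bundles of equal slope identifies its coimage and image as parabolic bundles.
\item A parabolic $G$-bundle of degree $d$ has a reduction to a parabolic subgroup $P_\nu$, with $\nu\in\langle\check R\rangle_\R$ and roots $\{\alpha:\alpha(\nu)\geq0\}$, that induces the Harder--Narasimhan filtration in every irreducible representation. The graded piece containing the weight $\chi$ has slope $\chi(\nu+d^c+\sum_h a_h^c)$.
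\item For fixed $d$ and $a_h$, the condition $\mu_{\max}(\ad)\leq c$ is open and defines a bounded family.
\item A semistable parabolic $G$-bundle with given $d$ and $a_h$ exists if and only if \eqref{eq:horn} is solvable, with $d_v=d$ and $g_v=g(C)$.
\end{enumerate}
\end{theorem}

For (1) see \cite{MS}. By (1) the Harder--Narasimhan filtrations form a tensor filtration, which gives (2); see \cite[\S10]{AB} and \cite{Cor}. Part (3) follows from the usual openness and boundedness theorems \cite{MS,Ram}. Part (4) is the Mehta--Seshadri correspondence for simply connected groups \cite{TW,BS}, with arbitrary real weights treated in \cite{BBP,BGM}. To reduce to that case, move $d$ into the weight at an extra point, pass to the adjoint group, lift to its universal cover, and use the Lefschetz principle.

\subsection{Metrics and frames}

Let $\fX$ be a semistable formal model of $X$ over $K^\circ$ with skeleton $\Gamma$ and smooth components $C_v$. For $g\geq2$ we make the canonical choice, namely the stable model with every loop subdivided at its midpoint. Let $\fX_v$ be the open formal subscheme supported on $C_v$ minus the nodes. An edge $h$ at $v$ gives a point $p_h\in C_v$. Near this node choose functions $z_h,z_{\bar h}$ with $z_hz_{\bar h}=q_h\in K$, such that $z_h$ reduces to a uniformizer of $C_v$. Then $\val q_h=\ell_h$, where $\val=-\log|\cdot|$.

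A valued extension $L/K$ is \emph{large} if it is algebraically closed and spherically complete with value group $\R$. The letter $L$ always denotes such a field, with valuation ring $L^\circ$, maximal ideal $L^{\circ\circ}$, and residue field $\tilde L$. We suppress base changes from the notation. Every point of $\M^\an$ is represented by a semistable bundle over some $L$, and two representatives become S-equivalent over a common large field.

\begin{definition}
A \emph{metric} on a $G$-bundle $E$ over $X_L$ is a choice, for each $v$, of a $G$-bundle on $\fX_v$ extending the restriction of $E$ to the generic fiber of $\fX_v$. Trivializations coming from these extensions are called \emph{integral}. We require that every edge $h\colon v\to v'$ has a \emph{frame}. This is a pair of trivializations $\varphi_h,\varphi_{\bar h}$ of $E$ over the generic fiber of an open neighborhood of the node, integral over $\fX_v$ and $\fX_{v'}$ respectively, such that
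\[
\varphi_h=\varphi_{\bar h}u_h\qquad\text{with }u_h\in T(L).
\]
\end{definition}

Identifying $\varphi_h$ with $\varphi_{\bar h}$ glues the extensions to a $G$-bundle $\mathfrak E$ on $\fX$ that is trivialized near the nodes. Conversely, such a bundle and a tuple $u=(u_h)$ with $u_{\bar h}=u_h^{-1}$ determine a metrized bundle, by regluing the generic fiber along the annuli. We call $(\mathfrak E,u)$ a \emph{presentation} of $E$. Its weight datum is
\[
d_v=\deg\mathfrak E|_{C_v},\qquad a_h=\val(u_h)/\ell_h .
\]
We write $\bar E_v$ for the parabolic $G$-bundle $\mathfrak E|_{C_v}$ with the weights $a_h$. To \emph{rescale} a metric is to multiply the integral trivializations over each $\fX_v$ by an element of $Z(G)^0(L)$. This does not change the metric on $\ad E$.

Let $x_\alpha$ denote the root subgroups. Let $\mathcal P_h\subseteq G(\tilde L(C_v))$ be the parahoric subgroup generated by $T(\mathcal O_{C_v,p_h})$ and the elements $x_\alpha(f)$ with $\ord_{p_h}f+\alpha(a_h)\geq0$.

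\begin{lemma}\label{lem:frames}
Let $E$ be a metrized bundle with frames.
\begin{enumerate}
\item Every equivalent weight datum is obtained by changing frames and rescaling.
\item For $\gamma\in\mathcal P_h$ there is a frame with the same $u_h$ in which the reduction $\bar\varphi_h$ is replaced by $\bar\varphi_h\gamma$. If $\gamma\equiv1\bmod z_h^n$, where $n\geq1$ exceeds all $|\alpha(a_h)|$, then $\bar\varphi_{\bar h}$ can be left unchanged.
\item Given a reduction of $\bar E_v$ to $P_\nu$, the frames can be chosen so that $\bar\varphi_h$ lies in it for all $h$ at $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The frame $(\varphi_h\lambda(z_h)^{-1},\varphi_{\bar h}\lambda(z_{\bar h}))$ realizes move (i). Multiplying both trivializations by an element of $N_G(T)(\mathbb Q)$ realizes (ii), and rescaling realizes (iii).

For (2) we must lift $\gamma$ to some $\tilde\gamma$ near the node that is integral over $\fX_v$ and such that $u_h\tilde\gamma u_h^{-1}$ is integral over $\fX_{v'}$. An element of $T(\mathcal O_{C_v,p_h})$ can be extended by a constant to the other branch and then lifted. For $x_\alpha(z_h^mf)$ with $f$ regular, lift $f$ to $\tilde f$. The valuation of $\alpha(u_h)z_h^m\tilde f$ at $v'$ is at least $(m+\alpha(a_h))\ell_h\geq0$. If $\gamma\equiv1\bmod z_h^n$, factor it in the big cell. Its torus factor is $1$ at $p_h$, and for its other factors the last inequality is strict.

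Since $\mathcal P_h$ contains an Iwahori subgroup, the Iwasawa decomposition \cite{BT} gives $G=\mathcal P_h\,N_G(T)\,P_\nu$ on $\tilde L(C_v)$-points. So (3) follows from the changes of frame above.
\end{proof}

We also use a surjection $G'\to G$ whose kernel is a central torus and for which $\pi_1(G')$ is torsion-free; see \cite[\S4.3]{GKUZ}.

\begin{lemma}\label{lem:metrics}
Every $G$-bundle $E$ on $X_L$ has a metric. Every presentation lifts to $G'$ and satisfies $\sum d_v=\deg E$.
\end{lemma}

\begin{proof}
Let $P\in X(L)$. If $P$ reduces to a smooth point, then $\mathcal O(P)$ extends to $\fX$. Otherwise $P$ is given by $z_h=c$ on an annulus. We then declare the section $1$ to be integral, and take $\varphi_h=z_h/(z_h-c)$ and $u_h=q_h/c$. Hence all line bundles, and so all $T$-bundles, have metrics.

Now let $P$ reduce to a smooth point. The bundle $E$ has a Borel reduction, which splits over the affine curve $X_L\setminus P$. So $E$ is the modification at $P$ of a metrized $T$-bundle by an $L$-point of the affine Grassmannian. The affine Grassmannian is ind-projective, so this point extends over $L^\circ$. The corresponding modification of $\mathfrak E$ presents $E$.

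The obstruction to lifting $\mathfrak E$ lies in the second Zariski cohomology of a curve, which vanishes. Trivializations near the nodes and the elements $u_h$ also lift. Degrees for $G'$ are detected by characters, so the last claim reduces to line bundles. There the degree is constant as $u$ varies, and the claim is clear for $u=1$.
\end{proof}

\subsection{Reduction and the determinant of cohomology}\label{sub:reduction}

Let $V$ be a metrized vector bundle of rank $r$, with $u_h=\operatorname{diag}(u_{h,i})$ and $b_{h,i}=\val(u_{h,i})/\ell_h$. Its fiber at the point $v\in X_L^\an$ has a norm $\|\cdot\|_v$. Let $V^\circ$ be the sheaf on $\fX$ of sections that are integral over all $\fX_v$, and let $\bar V=V^\circ/L^{\circ\circ}V^\circ$.

On an annulus, the $i$th coordinate $\sum c_mz_h^m$ of a section is integral at both ends exactly when
\[
\val c_m\geq0\quad\text{and}\quad\val c_m+(m+b_{h,i})\ell_h\geq0\qquad\text{for all }m.
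\]
After a change of frame we may assume $0\leq b_{h,i}<1$, and then these series are generated by $1$ and $z_{\bar h}/u_{h,i}$. Thus $V^\circ$ is coherent and flat over $L^\circ$, and $\bar V$ has the following description.

Extend $m\mapsto q_h^m$ to a homomorphism $\R\to L^\times$ with $\val q_h^\beta=\beta\ell_h$. Let $\gamma_h$ be the reduction of $\operatorname{diag}(u_{h,i}q_h^{-b_{h,i}})$. A section of $\bar V$ is a collection of sections $s_v$ of the $\bar V_v$, of order $\geq0$ everywhere, such that
\begin{equation}\label{eq:match}
s_{v'}(p_{\bar h})=\gamma_h\,s_v(p_h)\qquad\text{for all }h\colon v\to v'.
\end{equation}
Here $s_v(p_h)\in\tilde L^r$ lists the coefficients of $z_h^{-b_{h,i}}$, which are zero if $b_{h,i}\notin\Z$. Applying this description to the identity of $V$, with different frames on source and target, shows that the parabolic bundles $\bar V_v$ do not depend on the frames.

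If $\ord_{p_h}s=\beta$, let $\lead_h(s)\in\tilde L^r$ list the coefficients of $z_h^{\beta-b_{h,i}}$. For a subbundle $U_v\subseteq\bar V_v$, these vectors span a space $\lead_h(U_v)$ of dimension $\operatorname{rk}U_v$, graded by the weights of $U_v$. By choosing orthogonal bases one sees that $\lead_h$ is compatible with tensor products, top exterior powers, and annihilators.

We call a collection $U=(U_v)$ \emph{matched} if $\lead_{\bar h}(U_{v'})=\gamma_h\lead_h(U_v)$ for all $h$. We write $U$ also for the saturated subsheaf of $\bar V$ that it defines. Let $\{b\}$ be the fractional part of $b$. The sheaf of sections of $U_v$ of order $\geq0$ has Euler characteristic
\begin{equation}\label{eq:RRv}
\deg U_v-\sum\{b\}+(1-g_v)\operatorname{rk}U_v,
\end{equation}
where $b$ runs over all weights of $U_v$. If $U$ is matched, its weights at each node come in pairs $b,-b$. Each pair lowers the Euler characteristic by one, either because $\{b\}+\{-b\}=1$ or through \eqref{eq:match}. So for a divisor $D$ in the smooth locus,
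\begin{equation}\label{eq:RR}
\chi(U(D))=\sum_v\deg U_v+(\deg D+1-g)\operatorname{rk}U.
\end{equation}

By finiteness and base change \cite{FK}, the complex $R\Gamma(\fX,V^\circ)$ is perfect. Its determinant defines a norm on
\[
\lambda(V)=\det H^0(X_L,V)\otimes(\det H^1(X_L,V))^{-1}.
\]
Let $D$ be a sum of sections of the smooth locus of $\fX$ with $H^1(\bar V(D))=0$. Then the complex is represented by the map of finite free $L^\circ$-modules
\[
H_D^\circ=H^0(V^\circ(D))\longrightarrow J_D^\circ=H^0(V^\circ(D)/V^\circ).
\]
The module $H_D^\circ$ is the unit ball of $\max_v\|\cdot\|_v$ on $H_D=H^0(X_L,V(D))$, and it reduces to $H^0(\bar V(D))$.

\subsection{Flat metrics}

A metric on $E$ is \emph{flat} if every $\bar E_v$ is semistable. The \emph{slopes} of a flat vector bundle $V$ are the slopes of the $\bar V_v$. Their sum is the slope of $V$, and by rescaling we can make them vanish for $v\neq v_0$.

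\begin{lemma}\label{lem:max}
Let $V$ and $V'$ be flat vector bundles with the same slopes.
\begin{enumerate}
\item If the slopes are zero, a nonzero section $\eta$ of $\bar V$ has order $0$ at every point of every $C_v$. In particular, for $s\in H^0(X_L,V)$ the norm $\|s\|_v$ does not depend on $v$.
\item Let $\eta$ be a nonzero section of the reduction of $\Hom(\bigwedge^iV,\bigwedge^iV')$, with $\eta_v=\bigwedge^i\psi_v$ for linear maps $\psi_v$ of rank at most $i$. Then all $\psi_v$ have rank $i$. Their kernels and their images form matched collections with the same slopes as $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\eta_v\neq0$, it spans a line subbundle of degree $\sum_p\ord_p\eta_v$. Every term is nonnegative and the sum is at most $0$, so every term vanishes. By \eqref{eq:match}, $\eta$ is then nonzero at all neighbors of $v$, and hence everywhere. For the second claim, scale $s$ so that $\max_v\|s\|_v=1$ and reduce.

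(2) By (1), every $\eta_v$ is nonzero. It spans the line $\det(\bar V_v/\ker\psi_v)^{-1}\otimes\det(\operatorname{im}\psi_v)$, which therefore has degree $0$. By semistability, the quotient and the image have the slope of $\bar V_v$. The vector $\eta_v(p_h)=\lead_h(\eta_v)$ determines $\lead_h$ of the kernel and of the image, so these are matched by \eqref{eq:match}.
\end{proof}

\begin{proposition}\label{prop:flat}
\begin{enumerate}
\item A $G$-bundle with a flat metric is semistable.
\item Let $0\to V_1\to V_2\to V_3\to0$ be exact, and give the three bundles arbitrary flat metrics with the same slopes. At each $p_h$, the weights of $V_2$ are those of $V_1$ together with those of $V_3$.
\item All flat metrics on a $G$-bundle $E$ induce the same norm on $\lambda(\ad E)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Suppose that $U\subseteq\ad E$ has rank $i$ and positive degree. A power of $\det U$ has a nonzero section that vanishes at a point with smooth reduction. This is a section of a tensor power of $\bigwedge^i\ad E$, and it contradicts Lemma \ref{lem:max}(1).

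For (2) and (3), let $\psi\colon V\to V'$ be a map of generic rank $r$ between flat bundles with the same slopes. At each $v$ choose orthonormal bases with $\psi e_m=c_me'_m$ and $|c_1|\geq\dots\geq|c_r|>0$, and with $\psi e_m=0$ for $m>r$. Since $\|\bigwedge^i\psi\|_v=|c_1\cdots c_i|$, Lemma \ref{lem:max}(1) lets us take $c_m\in L$ independent of $v$. Call $i$ a \emph{jump} if $i\in\{0,r\}$ or $|c_i|>|c_{i+1}|$. For a jump $i$, put
\[
N_v^i=\langle\bar e_m:m>i\rangle\subseteq\bar V_v,\qquad I_v^i=\langle\bar e'_m:m\leq i\rangle\subseteq\bar V'_v.
\]
Apply Lemma \ref{lem:max} to the reduction of $\bigwedge^i\psi/(c_1\cdots c_i)$. It shows that $N^i$ is matched with the same slopes as $V$, and that $\det(\bar V_v/N_v^i)\cong\det I_v^i$ as parabolic bundles.

(2) Let $i<j$ be consecutive jumps. The reduction of $\bigwedge^{i+1}\psi/(c_1\cdots c_{i+1})$ has coimage $\det(\bar V_v/N^i_v)\otimes N^i_v/N^j_v$ and image $\det I^i_v\otimes I^j_v/I^i_v$. By Theorem \ref{thm:known}(1), we get $N^i_v/N^j_v\cong I^j_v/I^i_v$. Hence $\bar V_v/N_v^r$ and $I_v^r$ have the same weights. Here $N^r_v$ and $I^r_v$ are the reductions of $\ker\psi$ and $\operatorname{im}\psi$. Applying this to $V_1\to V_2$ and to $V_2\to V_3$ proves (2).

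(3) Let $\psi$ be the identity of $\ad E$, with two flat metrics. Then $|c_1\cdots c_r|=1$, and the two norms on $\det(J_D^\circ\otimes L)$ agree, because the adjoint representation has determinant $1$. Take $D$ so large that $H^1(N^i(D))=0$ for all jumps, and put $\chi_0=\deg D+1-g$. Choose a basis $(s_m)$ of $H_D$ that is orthonormal for the first norm and orthogonal for the second norm $\|\cdot\|'$.

If $i>0$ is a jump and $\|s_m\|'<|c_i|$, then $\bar s_m$ is a section of $N^i(D)$. By \eqref{eq:RR}, this happens for at most $(r-i)\chi_0$ of the $r\chi_0$ indices $m$. Therefore $\prod\|s_m\|'\geq|c_1\cdots c_r|^{\chi_0}=1$. So the second norm on $\det H_D$ is at least the first, and by symmetry they are equal.
\end{proof}

\section{Families of metrized bundles}

In this section, we place metrized bundles in compact families. We write $\fg^\circ=(\ad E)^\circ$ and denote its reduction by $\bar\fg$.

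\subsection{Perturbations}

Let $(\fU_i)$ be a finite affine cover of $\fX_L$ in which each node lies in only one member. Let $c=(c_{ij})$ be a cocycle of integral automorphisms of $E$ on the overlaps, with trivial reduction. Regluing by $c$ gives a metrized bundle $E^c$, which we call a \emph{perturbation} of $E$.

A \emph{family of perturbations} is a cocycle $c(t)$ with $c(0)=1$ whose entries are power series in $t=(t_1,t_2,\dots,t_N)$ with integral coefficients. It can be evaluated at any $t\in(L^{\circ\circ})^N$. It is \emph{versal} if the classes of the derivatives $\partial c/\partial t_j(0)$ generate $H^1(\fX,\fg^\circ)$. By Nakayama's lemma it suffices that they span $H^1(\bar\fg)$.

\begin{lemma}\label{lem:hensel}
Let $c(t)$ be versal, and let $c'\equiv1\bmod\varpi$ with $0\neq\varpi\in L^{\circ\circ}$. Then $E^{c'}$ is isometric to $E^{c(t)}$ for some $t\equiv0\bmod\varpi$. Suppose that $c'\equiv 1\bmod\varpi$ depends analytically on a point of a closed polydisc and equals $1$ at the center. Then $t$ and the isometry can be chosen analytically, with $t=0$ at the center.
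\end{lemma}

\begin{proof}
Pass to a common cover. Suppose we have $t\equiv0$ and isometries $g_i\equiv1$ modulo $\varpi$ over the $\fU_i$, such that
\[
g_ic'_{ij}g_j^{-1}=\exp(\varpi^m\zeta_{ij})\,c_{ij}(t)\qquad\text{with }\zeta_{ij}\in\fg^\circ.
\]
This holds for $m=1$ with $t=0$ and $g_i=1$. Modulo $\varpi$, the $\zeta_{ij}$ form a \v Cech cocycle. Since $H^1(\fg^\circ/\varpi)=H^1(\fg^\circ)/\varpi$, we can write
\[
\zeta_{ij}\equiv\sum_l\tau_l\frac{\partial c_{ij}}{\partial t_l}(0)+\xi_j-\xi_i\pmod\varpi
\]
with $\tau_l\in L^\circ$ and $\xi_i\in\fg^\circ(\fU_i)$. Replacing $t$ by $t+\varpi^m\tau$ and $g_i$ by $\exp(\varpi^m\xi_i)g_i$ raises $m$ by one, and the process converges. The exponentials converge and are isometries because $\operatorname{char}k=0$. With parameters, run the same iteration over the ring of restricted power series, choosing all corrections without constant term.
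\end{proof}

\subsection{Charts}

Fix $d$, the box $\Omega$ of Proposition \ref{prop:polytope}, and an integer $n\geq1$ exceeding all $|\alpha(a_h)|$ for $a\in\Omega$. Let $(d_v)$ be standard of degree $d$. Let $\mathcal B$ be the stack over $k$ that classifies, for every $v$, a $G$-bundle of degree $d_v$ on $C_v$ with a trivialization over the divisor $n\sum p_h$. It is smooth and irreducible.

Let $Y$ be a smooth affine formal $K^\circ$-scheme with irreducible special fiber and \'etale coordinates $y_j$. Let $\mathfrak E$ be a $G$-bundle on $\fX\times Y$, trivialized near $\{p\}\times Y$ for every node $p$, that induces a smooth map $Y_k\to\mathcal B$. We call the affinoid space
\[
Z=\big\{u\in(T^{E(\Gamma)})^\an:(\val(u_h)/\ell_h)_h\in\Omega\big\}\times Y_\eta
\]
a \emph{chart}. A point $z=(u,y)\in Z(L)$ presents a metrized bundle $E_z$ with weights $a(z)\in\Omega$. These bundles form an analytic family, which is algebraic over $\mathcal O(Z)$ by relative GAGA. So the semistable locus of $Z$ is Zariski open and has a continuous map $\pi$ to $\M^\an$.

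\begin{lemma}\label{lem:charts}
\begin{enumerate}
\item Varying $y$ in its residue class gives a versal family of perturbations of $E_z$.
\item Let $E$ have a presentation with standard weight datum and $a\in\Omega$. If its point in $\mathcal B$ lies in the image of $Y_k$, then $E$ is isometric to $E_z$ for some $z\in Z(L)$ with $a(z)=a$.
\item The images of the maps $Y_k\to\mathcal B$ form an open cover of $\mathcal B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider the sheaf of sections of the adjoint bundles on the $C_v$ that vanish to order $n$ at the $p_h$. By smoothness, the tangent space of $Y_k$ surjects onto its $H^1$. By the choice of $n$ it is a subsheaf of $\bar\fg$ with torsion quotient, so its $H^1$ surjects onto $H^1(\bar\fg)$.

(2) Choose a point of $Y(\tilde L)$ over the given point, lift it to $y\in Y(L^\circ)$, and let $u$ come from the presentation of $E$. The reductions of the presentations of $E$ and $E_{(u,y)}$ are isomorphic, compatibly with the frames modulo $z_h^n$. By Lemma \ref{lem:frames}(2) we can change the frames of $E$ so that the reduced frames correspond exactly. Lifting corresponding local trivializations then exhibits $E$ as a perturbation of $E_{(u,y)}$. Now apply (1) and Lemma \ref{lem:hensel}.

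(3) Take a smooth affine neighborhood $Y_k\to\mathcal B$ of a given $k$-point. After \'etale localization, the universal bundles are Zariski locally trivial \cite[Theorem 2]{DS}. After shrinking, they are trivial near each $\{p_h\}\times Y_k$, and the level structures take values in translates of the big cell. The big cell is open in an affine space, so the level structures extend to local trivializations. Glue along the nodes and lift to $K^\circ$. There is no obstruction, since $Y_k$ is smooth and affine and $\fX$ is a curve.
\end{proof}

Put $\mu_v(E)=\mu_{\max}(\ad\bar E_v)\geq0$ and $I(E)=\sum_v\mu_v(E)$. A metric is flat exactly when $I(E)=0$. Changing $a_h$ by $\delta$ while keeping $\mathfrak E$ fixed changes $\mu_v$ by at most $\max_\alpha|\alpha(\delta)|$, since this bounds the change of $\ord_{p_h}$.

\begin{proposition}\label{prop:compact}
\begin{enumerate}
\item For each $c$ there are finitely many charts such that every metrized bundle of degree $d$ with $I\leq c$ is, after rescaling, isometric to some $E_z$ in one of them.
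\item The function $z\mapsto I(E_z)$ is lower semicontinuous on every chart.
\item For a fixed metrized vector bundle $F$ on $X$, the norms on $\lambda(\ad E_z\otimes F)$ form a continuous metric over every chart.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemma \ref{lem:frames}(1) we may assume that the weight datum is standard with $a\in\Omega$. By Theorem \ref{thm:known}(3) and the bound above, the resulting points lie in a quasi-compact open part of $\mathcal B$. Now use Lemma \ref{lem:charts}.

(2) For fixed $a$, the condition $I\leq c$ is open on $Y_k$, so its preimage under the reduction map is closed in $Y_\eta$. Moreover, $I$ is uniformly Lipschitz in $a$.

(3) Put $V=\ad E_z\otimes F$. By boundedness we can choose $D$ and further sections $P_j$, in distinct residue classes away from $D$, such that $H^1(\bar V(D))=0$ and $H^0(\bar V(D-\sum P_j))=0$ for all $z$. The spaces $H_D$ then form a vector bundle on $Z$, and evaluation embeds them isometrically in $\bigoplus_jV_{P_j}$. The norms on $V_{P_j}$ and the lattices $J^\circ_D$ come from vector bundles on $Y$, so they are continuous.
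\end{proof}

\section{Tropicalization in arbitrary genus}

In this section, we prove that flat metrics exist and use them to define $\Trop$.

\subsection{Existence of flat metrics}

Let $F\neq0$ be a metrized vector bundle of slope $g-1$. For a metrized $G$-bundle $E$ put $V=\ad E\otimes F$, so that $\chi(V)=0$. The determinant of $H_D^\circ\to J_D^\circ$ is an element $\theta\in\lambda(V)^{-1}$ with $\|\theta\|\leq1$. It is nonzero exactly when $V$ has no cohomology, and in that case $E$ is semistable. Define
\[
f(E)=-\log\|\theta\|-Q,\qquad Q=\frac12\sum_{h\in E(\Gamma)}\ell_h\sum_i\{b_{h,i}\}(1-\{b_{h,i}\}),
\]
where the $b_{h,i}$ are the weights of $V$. The function $f$ is bounded below and invariant under isometries, rescaling, and field extension. It is a continuous map from every chart to $\R\cup\{\infty\}$. Put $C=2\sum_{h\in E(\Gamma)}\ell_h^{-1}$.

\begin{lemma}\label{lem:step}
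Suppose that $f(E)<\infty$, let $v$ be a vertex, and put $\mu=\mu_v(E)$. There are metrics $E_t$ on the same bundle, for small $t>0$, with
\[
f(E_t)\leq f(E)-t\mu^2+o(t)\qquad\text{and}\qquad I(E_t)\leq I(E)+Ct\mu.
\]
\end{lemma}

\begin{proof}
Take the reduction of $\bar E_v$ to $P_\nu$ from Theorem \ref{thm:known}(2), so that $\mu=\max_\alpha\alpha(\nu)$. By Lemma \ref{lem:frames}(3), we can cover $\fX_v$ by finitely many integral trivializations $\varphi$, including the $\varphi_h$, whose reductions lie in this $P_\nu$-reduction. Using a splitting of $\val\colon L^\times\to\R$, choose $\tau_t\in T(L)$ with $\val\tau_t=-t\nu$ that is central in the Levi subgroup of $P_\nu$.

Factor each transition function as $n^-ln^+$, with $l$ in the Levi subgroup and $n^\pm$ in the unipotent radicals of $P_{\pm\nu}$. All the $n^-$ are congruent to $1$ modulo some $\varpi\in L^{\circ\circ}$. So for small $t>0$, the conjugate $\tau_t^{-1}n^-ln^+\tau_t$ is integral and reduces to $\bar l$. Let $E_t$ be the metric in which the $\varphi\tau_t$ are integral over $\fX_v$, with no change at the other vertices. Its weights at $v$ are $a_h-t\nu/\ell_h$. If we kept the old weights, its adjoint bundle at $v$ would be the associated graded of the Harder--Narasimhan filtration, which has the same $\mu_{\max}$. This gives the bound on $I$.

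To compute $f$, choose bases of $V$ at $v$ from our trivializations of $E$ and integral bases of $F$. Give the $i$th basis vector the exponent $w_i=-\alpha(\nu)$ if it belongs to the root $\alpha$, and $w_i=0$ if it belongs to $\operatorname{Lie}T$. Then $\sum w_i=0$. Passing to $E_t$ multiplies the norm of the $i$th vector by $e^{tw_i}$ and adds $tw_i/\ell_h$ to $b_{h,i}$. Put $\beta_{h,i}=\lim_{t\downarrow0}\{b_{h,i}+tw_i/\ell_h\}$. The right derivative of $Q$ at $0$ is
\[
Q'=\sum_{h\text{ at }v}\sum_iw_i\big(\tfrac12-\beta_{h,i}\big)=-\sum_{h\text{ at }v}\sum_iw_i\beta_{h,i}.
\]

Take $D$ large on every component. The lattice $\det J_D^\circ$ does not depend on $t$, because $\det\operatorname{Ad}\tau_t=1$. So up to a constant, $-\log\|\theta\|$ is the logarithm $\delta(t)$ of the norm of a fixed generator of $\det H_D$. Embed $H_D$ in the sum of the fibers of $V$ at all vertices, and give the fibers at vertices other than $v$ the exponent $0$. The norm of the generator is the maximum of its Pl\"ucker coordinates, each multiplied by $e^{tw}$ for its total exponent $w$. Hence the right derivative $\delta'$ is the largest total exponent of a nonzero Pl\"ucker coordinate of $\bar H=H^0(\bar V(D))$. That is,
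\[
\delta'=\sum_ww\dim(\bar H_{\leq w}/\bar H_{<w}),
\]
where $\bar H_{\leq w}$ consists of the sections that involve only exponents at most $w$.

For large $D$ these dimensions are Euler characteristics. The part of $\bar V_v$ of exponent $w$ has slope $-w$ plus a constant, and it contributes \eqref{eq:RRv}, twisted by $D$, in exponent $w$. For $h$ at $v$ and $b_{h,i}\in\Z$, the $i$th condition in \eqref{eq:match} removes one dimension in exponent $\min(w_i,0)=w_i\beta_{h,i}$. All other contributions have exponent $0$. Using $\sum w_i=0$, we obtain
\[
\delta'=-\sum_iw_i^2-\sum_{h\text{ at }v}\sum_iw_i\beta_{h,i}.
\]
Thus $f$ has right derivative $\delta'-Q'=-\sum w_i^2\leq-\mu^2$.
\end{proof}

\begin{theorem}\label{thm:flat}
Every point $x\in\M^\an$ is represented by a bundle with a flat metric.
\end{theorem}

\begin{proof}
After extending $K$, we may assume that $K$ is large and that $x$ is represented by a metrized bundle $E_0$ over $K$. Since $\ad E_0$ is semistable, there is a bundle $F\neq0$ such that $\ad E_0\otimes F$ has no cohomology \cite[Theorem I.2]{Fa2}. Give $F$ any metric and put $c=f(E_0)+I(E_0)<\infty$.

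For $0<\epsilon\leq1$, consider the metrized bundles over large fields that represent $x$ and satisfy $f+\epsilon I\leq c$. Since $f$ is bounded below, $I$ is bounded on them, so they occur in finitely many charts. In each chart the set $\{f\leq c\}$ is compact and consists of semistable bundles. Its intersection with $\pi^{-1}(x)$ is therefore compact. By lower semicontinuity, some $E_\epsilon$ minimizes $f+\epsilon I$ among all metrized representatives of $x$.

Lemma \ref{lem:step} now gives $\mu_v(E_\epsilon)\leq C\epsilon$ for every $v$. So all the $E_\epsilon$ occur in one finite set of charts, inside the compact set $\{f\leq c\}\cap\pi^{-1}(x)$. On this set $I$ has infimum $0$, and the infimum is attained.
\end{proof}

\subsection{Tropicalizing semistable $G$-bundles}

For a chart $Z$ and $a\in\Omega$, let $\xi_a\in Z$ be the monomial point
\[
\Big|\sum_\chi f_\chi u^\chi\Big|_{\xi_a}=\max_\chi\ |f_\chi|_{\sup}\exp\Big(-\sum_h\ell_h\chi_h(a_h)\Big),\qquad f_\chi\in\mathcal O(Y_\eta).
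\]
It depends continuously on $a$ and lies over the generic point of $Y_k$. Let $\Omega^\sst\subseteq\Omega$ be the compact set of semistable standard data. For $a\in\Omega^\sst$ the bundle $E_{\xi_a}$ is flat, by Theorem \ref{thm:known}(3) and (4) and the irreducibility of $\mathcal B$.

Take finitely many charts as in Proposition \ref{prop:compact}(1) with $c=0$, and let $Z^\flat$ be the disjoint union of their flat loci. It is compact, and $\pi\colon Z^\flat\to\M^\an$ is surjective by Theorem \ref{thm:flat}. In particular, $\pi$ is a proper quotient map.

\begin{theorem}\label{thm:trop}
All flat representatives of a point $x\in\M^\an$ define the same tropical bundle $\Trop(x)\in\N^{d,\sst}_G(\Gamma)$. The map $\Trop$ is continuous and surjective.
\end{theorem}

\begin{proof}
The weight datum of a flat metric is semistable of degree $d$, by Theorem \ref{thm:known}(4) and Lemma \ref{lem:metrics}. Let $E$ and $E'$ be flat and S-equivalent over $L$. Rescale both so that $d_v^c+\sum_{h\text{ at }v}a_h^c=0$ for $v\neq v_0$. For each irreducible representation, the two associated vector bundles are flat with the same slopes, and they have the same Jordan--H\"older factors. After extending $L$, Theorem \ref{thm:flat} for general linear groups gives flat metrics on these stable factors, which we rescale to have the same slopes.

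We claim that the weights of a flat bundle $V$ are those of its Jordan--H\"older factors. Let $0=U^0\subset U^1\subset\dots$ be a Jordan--H\"older filtration, let $r_j=\operatorname{rk}U^j$, and let $\bar U^j_v\subseteq\bar V_v$ be the reduction of $U^j$. There are inclusions
\[
\det U^{j}\hookrightarrow\textstyle\bigwedge^{r_j}V\qquad\text{and}\qquad\det U^{j}\otimes U^{j+1}/U^{j}\hookrightarrow\textstyle\bigwedge^{r_j+1}V.
\]
The metrics on the factors make their sources flat, with the same slopes as their targets. Their images reduce to $\det\bar U^j_v$ and $\det\bar U^j_v\otimes\bar U^{j+1}_v/\bar U^j_v$. By the proof of Proposition \ref{prop:flat}(2), each source has the same weights as the reduction of its image. So $U^{j+1}/U^j$ has the weights of $\bar U^{j+1}_v/\bar U^j_v$, which proves the claim.

It follows that all irreducible characters agree on the elements $\exp(2\pi ia_h)$ and $\exp(2\pi ia'_h)$ of $T(\mathbb C)$. Hence $a'_h\in Wa_h+\check M$. Moves (i) and (ii) preserve our normalization, so we may assume that $a=a'$. Then $d_v-d'_v$ is torsion. This proves the first assertion when $\pi_1(G)$ is torsion-free.

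In general, lift both presentations to $G'$, and let $S$ be the kernel of $G'\to G$. The lifts are flat. Their polystable degenerations lift the same $G$-bundle, so they differ by an $S$-bundle. Twisting one lift by this $S$-bundle, with any metric, makes the lifts S-equivalent and does not change their images. Their weight data are then equivalent, and so are those of $E$ and $E'$.

Finally, $\Trop\circ\pi$ is the continuous map $z\mapsto[a(z)]$ on $Z^\flat$, so $\Trop$ is continuous. It is surjective because $\Trop\pi(\xi_a)=[a]$.
\end{proof}

\begin{example}
For $G=\mathbb G_m$, the frame in Lemma \ref{lem:metrics} shows that $\Trop\mathcal O(P)$ is the retraction of $P$ to $\Gamma$. So $\Trop$ is the map of \cite{BR}. On a Tate curve in degree $0$, every point of $\M^\an$ comes from a $T$-bundle of degree $0$. Its metric can be rescaled, as a $T$-bundle, to have all slopes zero, and it then induces a flat metric on the $G$-bundle. Thus $\Trop$ is the map to $(\Pic^0(\Gamma)\otimes\check M)/W$ of \cite{GKUZ}.
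\end{example}

\section{The skeleton of the moduli space}\label{sec:skeleton}

In this section, we assume that $g\geq2$ and prove Theorem \ref{thm:C}. Let $N=\dim\M$, and let $\fz$ be the center of $\operatorname{Lie}G$. The open set $\M^\rs$ is smooth and dense \cite{Fa2,BHo}. At its points $H^0(\ad E)=\fz$ and the tangent space is $H^1(\ad E)$, so
\[
\omega=\lambda(\ad E)\otimes(\det\fz)^{-1}.
\]
Give $\det\fz$ the norm coming from its rational structure. A flat metric on $E$ then defines the norm $\|\cdot\|_\can$ on this line.

\subsection{The K\"ahler seminorm}

Call a $K$-derivation $\partial$ from a subfield of $L$ to $L$ \emph{contracting} if $|\partial f|\leq|f|$ for all $f$. Temkin's seminorm on $\Omega_{\mathcal H(x)/K}$ is the largest seminorm with $\|df\|\leq|f|$ \cite{Tem}. For $x\in(\M^\rs)^\an$ and $L\supseteq\mathcal H(x)$, the Hahn--Banach theorem over $L$ therefore gives
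\[
\|\eta\|_\Kah=\max|\eta(\partial_1,\dots,\partial_N)|\qquad\text{for }\eta\in\omega_x,
\]
where the $\partial_j\colon\mathcal H(x)\to L$ are contracting. The maximum is attained, since finite-dimensional normed spaces over $L$ have orthonormal bases.

\begin{lemma}\label{lem:extend}
Every contracting derivation extends to a contracting derivation of $L$.
\end{lemma}

\begin{proof}
Take a maximal extension, with domain $L_0$. Then $L_0$ is complete. In residue characteristic $0$, a finite extension of $L_0$ is a tower of unramified extensions and totally ramified Kummer extensions. Each step has an orthogonal basis consisting of powers of one element $\vartheta$, whose minimal polynomial gives $|\partial\vartheta|\leq|\vartheta|$. So $L_0$ is algebraically closed.

Suppose that $t\in L\setminus L_0$. The closed balls with center $\partial c$ and radius $|t-c|$, for $c\in L_0$, meet pairwise. By spherical completeness we can define $\partial t$ to be a common point. Then $|\partial f/f|\leq1$ for all $f=t-c$, and hence for all $f\in L_0(t)^\times$. This contradicts maximality.
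\end{proof}

Let $E$ be metrized and let $\partial$ be a contracting derivation of $L$. Since $\fX$ is defined over $K^\circ$, the derivation acts on functions on $\fX_L$. Trivialize $E$ over a cover $(\fU_i)$, using frames at the nodes and integral trivializations elsewhere. Applying $\partial$ to coordinates defines operators $\nabla_i$ on $\ad E$. They preserve $\fg^\circ$ and act on $\bar\fg$, because $u_h^{-1}\partial u_h$ is integral. For the same reason, the logarithmic derivatives of the transition functions form a cocycle $\kappa_{ij}$ in $\fg^\circ$, with
\[
\nabla_i-\nabla_j=\ad\kappa_{ij}.
\]
Let $\kappa(\partial)\in H^1(\fg^\circ)$ be its class. Its image in $H^1(X_L,\ad E)$ is the Kodaira--Spencer class of $\partial$. We call $E$ \emph{generic} if the classes $\kappa(\partial)$ generate $H^1(\fg^\circ)$.

\begin{lemma}\label{lem:simple}
If $E$ is flat and generic, then $H^0(\bar\fg)=\fz$, and hence $h^1(\bar\fg)=N$.
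\end{lemma}

\begin{proof}
Suppose that $s\in H^0(\bar\fg)$ has $\ad s\neq0$. The coefficients of the characteristic polynomial of $\ad s$ are global functions, hence constant. If $\ad s$ is nilpotent, put $p=\mathrm{id}$. Otherwise let $p$ be the projection onto the generalized eigenspaces with nonzero eigenvalue, which is a polynomial in $\ad s$. Let $U\neq0$ be the saturation of the image of $p\circ\ad s$. By Lemma \ref{lem:max}(2), it is matched and has degree $0$ on every component. Since $g\geq2$, formula \eqref{eq:RR} gives $\chi(U)<0$.

In both cases $p\nabla_is$ is a section of $U$. In the second case this is clear. In the first case, at each generic point $s$ lies in one of the finitely many nilpotent orbits. This orbit is defined over $k$, so the derivative of $s$ is tangent to it, that is, it lies in the image of $\ad s$.

The map $p\circ\ad s\colon H^1(\bar\fg)\to H^1(U)$ is surjective, because the map of sheaves has torsion cokernel. It sends $\kappa(\partial)$ to the coboundary $p\nabla_js-p\nabla_is$. As $E$ is generic, $H^1(U)=0$, which contradicts $\chi(U)<0$.
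\end{proof}

\begin{proposition}\label{prop:compare}
The norms $\|\cdot\|_\can$ are independent of the flat metric and form a continuous metric on $\omega$. We have $\|\cdot\|_\Kah\leq\|\cdot\|_\can$. If $E$ is any flat representative of $x\in(\M^\rs)^\an$, then equality holds at $x$ if and only if $E$ is generic.
\end{proposition}

\begin{proof}
Independence is Proposition \ref{prop:flat}(3). Continuity follows from Proposition \ref{prop:compact}(3), since $Z^\flat\to\M^\an$ is proper and surjective.

Write $H_D^\circ=H^0(\fg^\circ)\oplus A$, so that $0\to A\to J_D^\circ\to H^1(\fg^\circ)\to0$ is exact. Let $\eta$ have canonical norm $1$, and let $\partial_1,\dots,\partial_N$ be contracting derivations. By Lemma \ref{lem:extend} we may assume that they are defined on $L$. Lifting the classes $\kappa(\partial_j)$ gives a map
\[
A\oplus(L^\circ)^N\longrightarrow J_D^\circ
\]
of free modules of equal rank, whose determinant has absolute value $|\eta(\partial_1,\dots,\partial_N)|$. This number is at most $1$, with equality exactly when the $\kappa(\partial_j)$ generate $H^1(\fg^\circ)$. By Lemma \ref{lem:simple}, if all the classes $\kappa(\partial)$ generate, then $N$ of them do.
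\end{proof}

\subsection{The retraction}

Let $Z$ be a chart. Let $\mathbf D$ be the tuple of commuting derivations consisting of the $\partial/\partial y_j$ and the logarithmic derivatives along the torus coordinates. For $z\in Z$ and $0\leq r\leq1$, define $z_r\in Z$ by
\[
|f(z_r)|=\sup_m|\mathbf D^mf(z)|\,r^{|m|}.
\]
For $r<1$, this is the Gauss point of the polydisc of radius $r$ around $z=(u,y)$, in the coordinates $\log(u'/u)$ and $y'-y$. All points of this polydisc present perturbations of $E_z$, because a factor $u'_h/u_h$ with trivial reduction can be absorbed into the transition functions on one side of the node.

For $r=1$ we get $z_1=\xi_{a(z)}$. Indeed, after translating by $u$ and dividing by a scalar of absolute value $|f(\xi_{a(z)})|$, a nonzero $f$ reduces to a nonzero function on the smooth irreducible variety $T^{E(\Gamma)}\times Y_{\tilde L}$. Some Taylor coefficient of this reduction is nonzero.

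The map $(z,r)\mapsto z_r$ is continuous. For $r<1$ this follows from uniform convergence, and at $r=1$ from Dini's theorem. It fixes each $\xi_a$, and it preserves both $a(z)$ and flatness.

\begin{lemma}\label{lem:generic}
If $E_z$ is flat and generic, then $\pi(z)=\pi(\xi_{a(z)})$.
\end{lemma}

\begin{proof}
Choose contracting derivations $\partial_1,\dots,\partial_N$ of $L$ whose classes generate $H^1(\fg^\circ)$. Consider the $K$-algebra homomorphism
\[
\iota_t=\exp(t_1\partial_1)\cdots\exp(t_N\partial_N)\colon L\longrightarrow L[[t]].
\]
The coefficients of $\iota_t(f)$ have absolute value at most $|f|$. Applying $\iota_t$ to the transition functions of $E_z$ therefore gives a family of perturbations $c(t)$. Its derivatives are the $\kappa(\partial_j)$, up to sign, so it is versal.

Let $L'/L$ be large and $t\in(L'^{\circ\circ})^N$. Evaluating $\iota_t$ gives an isometric $K$-embedding $L\to L'$, and $E_z^{c(t)}$ is the base change of $E_z$ along it. So it represents the same point $\pi(z)$ of $\M^\an$. By Lemma \ref{lem:hensel}, \emph{every} perturbation of $E_z$ over $L'$ represents $\pi(z)$. In particular $\pi(z_r)=\pi(z)$ for $r<1$, and we let $r$ tend to $1$.
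\end{proof}

\begin{theorem}\label{thm:main}
The maximum of $\|\cdot\|_\Kah/\|\cdot\|_\can$ on $(\M^\rs)^\an$ is $1$. The map $\Trop$ restricts to a homeomorphism from the maximum locus $\Sigma(\M)$ onto $\N^{d,\sst}_G(\Gamma)$. The formula $\rho(\pi(z))=\pi(z_1)$, for $z\in Z^\flat$, defines a continuous retraction onto $\Sigma(\M)$. It satisfies $\Trop\circ\rho=\Trop$, and its fibers are path-connected.
\end{theorem}

\begin{proof}
Fix a chart $Z$ and put $\sigma(a)=\pi(\xi_a)$ for $a\in\Omega^\sst$. By Lemma \ref{lem:charts}(1), the Kodaira--Spencer maps of the family on $Z$ are surjective. So the preimage of $\M^\rs$ is a nonempty Zariski open subset of $Z$. It contains $\xi_a$, because $\xi_a$ is a norm on $\mathcal O(Z)$. The derivations $\partial/\partial y_j$ are contracting on $\mathcal H(\xi_a)$, so $E_{\xi_a}$ is generic by Lemmas \ref{lem:charts}(1) and \ref{lem:extend}. By Proposition \ref{prop:compare}, the maximum is $1$ and $\sigma(a)\in\Sigma(\M)$.

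The point $\sigma(a)$ does not depend on the chart. Indeed, the point $\xi'_a$ of a second chart lies over the generic point of $\mathcal B$, which is in the image of $Y_k$. By Lemma \ref{lem:charts}(2), its bundle is isometric to some $E_z$ with $z\in Z$ and $a(z)=a$. Since $\pi(z)=\pi(\xi'_a)$ lies in $\Sigma(\M)$, the bundle $E_z$ is generic. Lemma \ref{lem:generic} gives $\pi(\xi'_a)=\sigma(a)$.

Now let $x\in\Sigma(\M)$, and let $a\in\Omega^\sst$ be any representative of $\Trop(x)$. By Theorem \ref{thm:flat} and Lemmas \ref{lem:frames}(1) and \ref{lem:charts}, we have $x=\pi(z)$ for a flat point $z$ of some chart with $a(z)=a$. By Proposition \ref{prop:compare} the bundle $E_z$ is generic, so $x=\sigma(a)$.

Thus $\Sigma(\M)=\sigma(\Omega^\sst)$ is compact, and $\Trop$ maps it bijectively onto the Hausdorff space $\N^{d,\sst}_G(\Gamma)$. This restriction is therefore a homeomorphism. The stated formula says that $\rho=(\Trop|_{\Sigma(\M)})^{-1}\circ\Trop$. Finally, the path $r\mapsto\pi(z_r)$ joins $\pi(z)$ to $\rho(\pi(z))$ within one fiber.
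\end{proof}

\subsection{Vector bundles of coprime rank and degree}

In this case the paths above assemble into a homotopy.

\begin{theorem}\label{thm:coprime}
If $G=\GL_m$ and $\gcd(m,d)=1$, then $(\pi(z),r)\mapsto\pi(z_r)$ is a strong deformation retraction of $\M^\an$ onto $\Sigma(\M)$.
\end{theorem}

\begin{proof}
Since $Z^\flat\times[0,1]\to\M^\an\times[0,1]$ is a quotient map, we need only show that the map is well defined for $0<r<1$. Suppose that $\pi(z)=\pi(z')$. Over a common large field, $E_z$ and $E_{z'}$ are two flat metrics on the same stable bundle. Rescale them to have the same slopes, and apply the construction in the proof of Proposition \ref{prop:flat} to the identity. For a jump $0<i<m$, formula \eqref{eq:RR} would give $\chi(N^i)=(m-i)(d/m+1-g)$, which is not an integer. So there is no such jump, and the two metrics agree up to rescaling.

The polydiscs $B$ and $B'$ of radius $r$ around $z$ and $z'$ thus come from two versal families of perturbations of one bundle. Lemma \ref{lem:hensel} gives morphisms $B\to B'$ and $B'\to B$ that preserve the centers and commute with the maps to $\M$. Embed $\M$ in a projective space. Line bundles on closed polydiscs are trivial, so both maps lift to the affine cone, and we can make the lifts agree at the centers. Under $B\to B'$ or $B'\to B$ the two lifts differ by a unit. This unit is $1$ at the center, so it has absolute value $1$ everywhere. Hence every homogeneous polynomial has the same supremum on $B$ and on $B'$. These suprema are its absolute values at the Gauss points, so $\pi(z_r)=\pi(z'_r)$.
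\end{proof}

\end{document}
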